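\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[hmargin=3.5cm,vmargin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{closing}{Closing lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{qsnonum}{Question}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\eps{\varepsilon}
\def\cD{\mathcal{D}}
\def\cI{\mathcal{I}}
\def\cM{\mathcal{M}}
\def\cT{\mathcal{T}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[$C^{1+\eps}$-approximation by integrable diffeomorphisms]{$C^{1+\eps}$-approximation of entropy-zero diffeomorphisms of surfaces by integrable ones}
\author{Claude}
\date{Autonomous unpublished manuscript}


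\begin{abstract}
Katok asked whether a low-dimensional conservative system of zero topological entropy must be a limit of integrable systems. We prove that this holds for area-preserving diffeomorphisms of closed surfaces in the $C^{1+\eps}$-topology, for every $\eps<2/5$. Here integrable means having a first integral which is not constant on any open set. In fact, a smooth area-preserving diffeomorphism is such a limit precisely when it is not Anosov.

The main step extends Newhouse's dichotomy from $C^1$ to $C^{1+\eps}$: a generic area-preserving diffeomorphism is Anosov or has a dense set of elliptic periodic points. In place of Franks' lemma we use almost convex generating functions and Brouwer's fixed point theorem.
\end{abstract}

\maketitle

\section{Introduction}

A question of Katok \cite[Problem 1]{Ka1}, which goes back to his work with Anosov \cite{AK}, asks whether every conservative system of zero topological entropy in low dimension is a limit of integrable systems. The relevant dimensions are two for maps and three for flows. This paper is about maps.

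Let $\Sigma$ be a closed connected surface with an area form $\omega$, and let $\Diff^\infty_\omega(\Sigma)$ be the group of smooth diffeomorphisms preserving $\omega$. For $0<\eps<1$ we denote by $\cD^{1+\eps}$ its closure in the $C^{1+\eps}$-topology. This is a complete metric space consisting of area-preserving $C^{1+\eps}$-diffeomorphisms.

To make Katok's question precise one needs a notion of integrability and a topology. We follow Bramham's account of Katok's text \cite[Section 1.1]{Br}. A diffeomorphism is \emph{integrable} if it has a \emph{first integral}, that is, an invariant continuous function which is not constant on any non-empty open set. The topology should be at least as fine as $C^{1+\eps}$ for some $\eps>0$, so that the entropy is lower semicontinuous \cite{Ka2}.

\begin{qsnonum}
Is every entropy-zero $f\in\Diff^\infty_\omega(\Sigma)$ a $C^{1+\eps}$-limit of integrable area-preserving diffeomorphisms?
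\end{qsnonum}

The closest earlier results concern the $C^0$-topology. Bramham \cite{Br} approximated irrational pseudo-rotations of the disk by periodic maps, which need not preserve area, and Le Calvez \cite{LC} found a finite-dimensional proof. Brandenbursky and Khanevsky \cite{BK} showed that integrable maps cannot be replaced by autonomous ones. Their examples are themselves integrable, so they do not decide Katok's question.

We give a positive answer, and we determine all smooth maps which can be approximated.

\begin{thm}\label{T:main}
Let $0<\eps<2/5$. A diffeomorphism $f\in\Diff^\infty_\omega(\Sigma)$ is a $C^{1+\eps}$-limit of integrable elements of $\cD^{1+\eps}$ if and only if it is not Anosov. In particular, every entropy-zero $f$ is such a limit. The first integrals of the approximating maps can be chosen $C^\infty$, with nowhere dense critical set.
\end{thm}

The theorem also holds in the setting of \cite{BK}, that is, for Hamiltonian diffeomorphisms supported in the interior of a compact surface with boundary (Remark~\ref{R:boundary}). An approximating map is built by inserting, one after another, invariant families of disks on which it acts by rotations. To make these disks dense we prove the following result.

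\begin{thm}\label{T:elliptic}
Let $0<\eps<2/5$, let $f\in\Diff^\infty_\omega(\Sigma)$ be non-Anosov, and let $V\subset\Sigma$ be a non-empty open set. Then $f$ is a $C^{1+\eps}$-limit of elements of $\Diff^\infty_\omega(\Sigma)$ which have an elliptic periodic point in $V$. Consequently, a generic element of $\cD^{1+\eps}$ is Anosov or has a dense set of elliptic periodic points.
\end{thm}

\begin{cor}\label{C:stable}
Let $0<\eps<2/5$ and $f\in\Diff^\infty_\omega(\Sigma)$. Suppose that the elements of $\Diff^\infty_\omega(\Sigma)$ in some $C^{1+\eps}$-neighborhood of $f$ are all topologically transitive, or are all topologically conjugate to $f$. Then $f$ is Anosov.
\end{cor}

In the $C^1$-topology Theorem~\ref{T:elliptic} is due to Newhouse \cite{Ne}. To our knowledge neither this dichotomy nor the corollary was known in any finer topology. The $C^r$-results that we know of start from a homoclinic tangency or from an elliptic point, see for example \cite{Du,GTS}.

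The $C^1$-proof takes a weakly hyperbolic periodic orbit and rotates the derivative along it without moving the orbit, as in Franks' lemma \cite{Fr}. A rotation by an angle $\theta$ in a ball of radius $\rho$ has $C^{1+\eps}$-size $\theta\rho^{-\eps}$. The ball must avoid the rest of the orbit, so $\rho$ is out of control.

We keep the idea of rotating, but we let the orbit move. Our perturbations have generating functions which are convex up to a negligible error. Hence all visits of the orbit to the support push its index in the same direction, however many there are. Brouwer's theorem then supplies a perturbation which is strictly convex along a short, weakly hyperbolic piece of its own orbit. The index changes, so some orbit has to degenerate. The only deep outside input is the smooth closing lemma.

We point out the limits of Theorem~\ref{T:main}. The approximating maps are of class $C^{1+\eps}$, and we do not show that they can be taken smooth. Their invariant circles fill a dense open set, which may have small area. They may also have positive entropy, see Section~\ref{S:final}.

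\section{Islands, periodic orbits and hyperbolicity}\label{S:tools}

Fix a Riemannian metric with area form $\omega$. Unless stated otherwise, all maps belong to $\Diff^\infty_\omega(\Sigma)$. A periodic point $z$ of minimal period $q$ is \emph{elliptic} if $|\tr Df^q(z)|<2$ and \emph{hyperbolic} if $|\tr Df^q(z)|>2$.

A closed disk $D$ is an \emph{island} of $f$ if, for some $q\geq1$, the disks $D,\dots,f^{q-1}(D)$ are disjoint, and a Darboux chart defined near $D$ takes $D$ to a round disk and conjugates $f^q$ near $D$ to a rotation about its center. We write $\widehat D$ for the union of the iterates of $D$.

A map $f$ is \emph{rational} if the class of the closed $2$-form induced by $\omega$ on its mapping torus is a real multiple of a rational class. Rational maps are $C^\infty$-dense. The identity is rational, and composition with a Hamiltonian diffeomorphism preserves rationality. The first smooth closing lemma for surface maps is due to Asaoka and Irie \cite{AI}. We use the following form, proved in \cite{EH} together with \cite{CPPZ}; see also \cite{CPZ}.

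\begin{closing}
Let $f$ be rational and let $U$ be a non-empty open set. There are arbitrarily $C^\infty$-small diffeomorphisms $\psi$, generated by Hamiltonians supported in $U$, such that $\psi\circ f$ has a periodic point in $U$.
\end{closing}

We measure hyperbolicity by an operator, following Mather \cite{Ma}; compare the phonon gap of \cite{AMB}. For a sequence of vectors $\xi_n\in T_{f^n(z)}\Sigma$, $n\in\ZZ$, put
\[
(L\xi)_n=\xi_n-Df\,\xi_{n-1},\qquad K(f,z)=\sup_\xi\frac{\|\xi\|}{\|L\xi\|}\in(0,\infty].
\]
Here $\|\cdot\|$ is the $\ell^2$-norm and $\xi$ ranges over non-zero finitely supported sequences. The function $K$ is constant along orbits and finite at hyperbolic periodic points. It is lower semicontinuous in $(f,z)$ for the $C^1$-topology, since each ratio involves only a finite piece of the orbit.

\begin{lem}\label{L:unbounded}
If $f$ is not Anosov, then $K(f,\cdot)$ is unbounded on every non-empty open set $V$.
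\end{lem}

\begin{proof}
Otherwise it is bounded on the closure $\Lambda$ of $\bigcup_n f^n(V)$. Suppose that a vector $v\neq0$ over $\Lambda$ has a bounded orbit $(v_n)_{n\in\ZZ}$. The sequence $\xi_n=\max(0,1-|n|/r)\,v_n$ satisfies $\|\xi\|\geq|v|$ and $\|L\xi\|^2=O(1/r)$, which is impossible for large $r$. So there is no such vector. Also $f|_\Lambda$ is chain recurrent, by Poincar\'e recurrence.

A compact invariant set with these two properties is uniformly hyperbolic \cite{SS,Se}. A $C^2$ volume-preserving diffeomorphism of a closed connected manifold which has a hyperbolic set of positive volume is Anosov \cite{BV,Xi}. This is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{T:elliptic}}\label{S:elliptic}

Fix $\eps<2/5$. For each $x\in\Sigma$ choose a Darboux chart $\chi_x$ centered at $x$ whose differential at $x$ is an isometry. We take these charts on balls of a fixed radius, with uniformly bounded derivatives. Let $J$ be the rotation of $\RR^2$ by $\pi/2$, and let $I$ be the identity matrix.

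\subsection{Generating functions}\label{SS:gen}

By Weinstein's theorem \cite{We} there is a symplectomorphism $(\pi_0,\pi_1)$ from a neighborhood of the zero section of $T^*\Sigma$ onto a neighborhood of the diagonal in $(\Sigma\times\Sigma,-\omega\oplus\omega)$, which sends the zero covector at $m$ to $(m,m)$. For nearby points $y,y'$ let $m(y,y')$ be the base point of the covector $(\pi_0,\pi_1)^{-1}(y,y')$. For a smooth $C^2$-small function $H$ put
\[
\phi_H=(\pi_1\circ dH)\circ(\pi_0\circ dH)^{-1}.
\]
The isotopy $t\mapsto\phi_{tH}$ is generated by a Hamiltonian supported in $\supp H$. The map $\phi_H$ moves points by $O(\|H\|_{C^1})$, and it tends to the identity in $C^{1+\eps}$ when $H\to0$ in $C^{2+\eps}$.

Work in one of our charts, with coordinates $(m,p)$ on $T^*\Sigma$. Along the zero section $\partial_m\pi_0=\partial_m\pi_1=I$, and the symplectic condition gives $\partial_p\pi_1-\partial_p\pi_0=\pm J$. We choose the sign of the canonical form so that this is $J$. Differentiating the definition of $\phi_H$ gives
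\begin{equation}\label{E:derivative}
D\phi_H(y)=I+JS+O\bigl(\|H\|_{C^1}+\|H\|_{C^2}^2\bigr),
\end{equation}
where $S$ is the matrix of second derivatives of $H$ at the single point $m(y,\phi_H(y))$.

\subsection{Almost convex functions}

We write $\nabla^2H\geq a$ if the Riemannian Hessian of $H$ is at least $a$ times the metric. In the next lemma no separation between the points of $Z$ is assumed.

\begin{lem}\label{L:convex}
Let $\zeta\colon\Sigma\to[0,1]$ be smooth. There are $C,c>0$ with the following property. Let $\theta>0$, $k\geq1$ and $0<\rho\leq1/k$, and let $Z\subset\{\zeta=1\}$ have at most $k$ points. Then there is a smooth function $H$, supported in $\supp\zeta$, such that
\begin{gather*}
\|H\|_{C^1}\leq C\theta k\rho,\qquad \|H\|_{C^2}\leq C\theta,\qquad \|H\|_{C^{2+\eps}}\leq C\theta\rho^{-\eps},\\
\nabla^2H\geq-C\theta k\rho\ \text{ on }\Sigma,\qquad \nabla^2H\geq c\theta-C\theta k\rho\ \text{ on }Z.
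\end{gather*}
\end{lem}

\begin{proof}
Fix a finite atlas with coordinates $(u_{i1},u_{i2})\in(-1,1)^2$ and a subordinate partition of unity $\beta_i$. The coordinate $u_{ij}$ takes at most $k$ values on $Z$. Mollify the indicator function of the $\rho/2$-neighborhood of these values at scale $\rho/4$. This gives a smooth $b_{ij}\colon\RR\to[0,1]$ which equals $1$ at these values and satisfies $\int b_{ij}\leq k\rho$ and $|b_{ij}'|\leq C/\rho$.

Define $h_{ij}$ by $h_{ij}''=\theta b_{ij}$ and $h_{ij}(0)=h_{ij}'(0)=0$. Then $|h_{ij}|$ and $|h_{ij}'|$ are at most $\theta k\rho$ on $(-1,1)$. Put $H=\zeta\sum_{i,j}\beta_i\,h_{ij}(u_{ij})$. We have
\[
\nabla^2H=\theta\zeta\sum_{i,j}\beta_i\,b_{ij}(u_{ij})\,du_{ij}^2+O(\theta k\rho).
\]
The sum is non-negative everywhere and uniformly positive definite on $Z$. This proves all claims except the H\"older bound. That bound follows by interpolation between $\|H\|_{C^2}\leq C\theta$ and $\|H\|_{C^3}\leq C\theta/\rho$.
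\end{proof}

\subsection{An index for periodic orbits}\label{SS:index}

What follows is a finite-dimensional version of the Conley--Zehnder index and of its monotonicity; compare \cite{Jo}. Let $N=2\ell$ and let $J$ act blockwise on $\RR^N=(\RR^2)^\ell$. Let $T$ and $P$ be symplectic matrices, so that $T^tJT=P^tJP=J$, and assume that $I-T$ and $I+P$ are invertible. The Cayley transforms
\[
G=(I+T)(I-T)^{-1}J,\qquad W=J^{-1}(P-I)(P+I)^{-1}
\]
are symmetric, as one checks by substituting $T^t=JT^{-1}J^{-1}$ and $P^t=JP^{-1}J^{-1}$. Consider the symmetric matrix
\[
\cM(W)=\begin{pmatrix}W&I\\ I&G\end{pmatrix}.
\]

\begin{lem}\label{L:index}
\begin{enumerate}
\item $\cM(W)$ is invertible if and only if $I-PT$ is invertible.
\item $\cM(0)$ has $N$ positive and $N$ negative eigenvalues.
\item Let $K>0$, $0<\gamma\leq1$ and $s=\pm1$. Let $\Pi$ be an orthogonal projection and $w\in\im\Pi$ a unit vector. Suppose that
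\[
\|G\|\leq3K,\qquad s\langle Gw,w\rangle\geq\gamma K,\qquad sW\geq\frac{2}{\gamma K}\,\Pi-\frac{\gamma}{50K}\,(I-\Pi).
\]
Then $\cM(W)$ has at least $N+1$ eigenvalues of sign $s$.
\end{enumerate}
\end{lem}

\begin{proof}
The matrix $\cM(W)$ is invertible exactly when $I-WG$ is. So (1) follows from
\[
2(I-PT)=(P+I)\bigl((I-T)-JW(I+T)\bigr)=(P+I)\,J\,(I-WG)\,J^{-1}(I-T).
\]
For (2), deform $G$ linearly to $0$; the matrix stays invertible.

Replacing $(W,G)$ by $(-W,-G)$ turns $\cM$ into a matrix congruent to $-\cM$, so in (3) we may assume $s=1$. The number of positive eigenvalues is monotone in $W$. Hence we may also assume that $W$ equals its lower bound, which is invertible. Then $\cM(W)$ is congruent to $W\oplus(G-W^{-1})$. The first summand has $d=\operatorname{rank}\Pi$ positive eigenvalues. For $v\in\ker\Pi$ and $t\in\RR$,
\[
\bigl\langle(G-W^{-1})(v+tw),v+tw\bigr\rangle\geq K\Bigl(\frac{47}{\gamma}|v|^2-6|v||t|+\frac\gamma2\,t^2\Bigr).
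\]
The right-hand side is positive definite, since $36<94$. So the second summand has at least $N-d+1$ positive eigenvalues.
\end{proof}

\subsection{Construction of a degenerate orbit}

The next proposition is the main step. Its threshold $K_0$ does not depend on the period.

\begin{prop}\label{P:key}
Let $B,\eta>0$, let $\zeta\colon\Sigma\to[0,1]$ be smooth, and let $\Lambda$ be a compact subset of the interior of $\{\zeta=1\}$. There is $K_0$ with the following property. Suppose that $\|f\|_{C^2}\leq B$, and that $x$ is a periodic point of $f$ whose orbit lies in $\Lambda$ and satisfies $K_0\leq K(f,x)<\infty$. Then there is a smooth $H$, supported in $\supp\zeta$, such that $\|H\|_{C^{2+\eps}}<\eta$ and $\phi_H\circ f$ has a non-hyperbolic periodic point at distance less than $\eta$ from $x$.
\end{prop}

\begin{proof}
Fix $\tau\in(0,1/3)$ such that $\tau+\eps(5/2+3\tau)<1$. Write $K=K(f,x)$ and put
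\[
\theta=K^{-1+\tau},\qquad\delta=K^{-1-\tau},\qquad\sigma=K^{-5/2-2\tau},\qquad\rho=K^{-5/2-3\tau}.
\]
Then $\theta K\rho=\sigma\leq\delta$ and $\theta^2\leq\delta$. Moreover $\theta\rho^{-\eps}\to0$ as $K\to\infty$. The constants $C,c$ below do not depend on $f$, $x$, $K$ or the period, and $K$ is assumed to be large.

Let $x_n=f^n(x)$, $\chi_n=\chi_{x_n}$, $f_n=\chi_n\circ f\circ\chi_{n-1}^{-1}$ and $A_n=Df_n(0)$. In these charts $(L\xi)_n=\xi_n-A_n\xi_{n-1}$. For any real sequence $\psi$ we have
\begin{equation}\label{E:leibniz}
L(\psi\xi)_n=\psi_n(L\xi)_n+(\psi_n-\psi_{n-1})A_n\xi_{n-1}.
\end{equation}

\emph{Step 1: a short, weakly hyperbolic piece of the orbit.}
Choose a finitely supported $\xi\neq0$ with $\|L\xi\|\leq2\|\xi\|/K$. Let $r=\lceil K\rceil$ and $\psi^j_n=\max(0,r-|n-j|)$ for $j\in\ZZ$. The sum $\sum_j(\psi^j_n)^2$ does not depend on $n$ and is at least $r^3/3$, while $\sum_j(\psi^j_n-\psi^j_{n-1})^2=2r$. By \eqref{E:leibniz},
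\[
\sum_j\|L(\psi^j\xi)\|^2\leq\frac{C}{K^2}\sum_j\|\psi^j\xi\|^2.
\]
Hence some $v=\psi^j\xi\neq0$ satisfies $\|Lv\|\leq C\|v\|/K$. Both $v$ and $Lv$ are supported in an interval $\cI$ of at most $4K$ integers.

Let $\ell>4K$ be a multiple of the period of $x$, and identify $\ell$-periodic sequences with $\RR^N$, $N=2\ell$. On this space $L=I-T$, where $(T\xi)_n=A_n\xi_{n-1}$ is symplectic. Truncating a periodic sequence to a large number of periods and using the definition of $K$, we get $\|(I-T)^{-1}\|\leq K$. Thus the matrix $G=(2(I-T)^{-1}-I)J$ of Section~\ref{SS:index} satisfies $\|G\|\leq3K$.

Let $\Pi$ be the projection to the coordinates in $\cI$. The vector $v$ shows that $\|\Pi(I-T)^{-1}\Pi\|\geq cK$. Since $\Pi$ commutes with $J$, we get $\|\Pi G\Pi\|\geq\gamma K$ for a constant $\gamma\in(0,1]$. As $G$ is symmetric, there are a unit vector $w\in\im\Pi$ and a sign $s$ such that
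\begin{equation}\label{E:weak}
s\langle Gw,w\rangle\geq\gamma K.
\end{equation}

\emph{Step 2: the perturbed orbits are confined.}
Call a smooth function $H$ \emph{admissible} if it is supported in $\supp\zeta$ and
\[
\|H\|_{C^1}\leq C_1\sigma,\qquad\|H\|_{C^2}\leq C_1\theta,\qquad\|H\|_{C^{2+\eps}}\leq C_1\theta\rho^{-\eps},\qquad s\nabla^2H\geq-C_1\sigma.
\]
Here $C_1$ is four times the constant $C$ of Lemma~\ref{L:convex}. The admissible functions form a convex set containing $0$.

Let $\cT=\{\xi\in\RR^N:|\xi_n|\leq\delta\text{ for all }n\}$. For admissible $H$ put $g_n=\chi_n\circ\phi_H\circ f\circ\chi_{n-1}^{-1}$. A \emph{solution} for $H$ is a point $\xi\in\cT$ with $\xi_n=g_n(\xi_{n-1})$ for all $n$. It corresponds to an $\ell$-periodic orbit $y_n=\chi_n^{-1}(\xi_n)$ of $\phi_H\circ f$.

By Taylor's formula a solution satisfies $|(L\xi)_n|\leq C\delta|\xi_{n-1}|+C\|H\|_{C^1}$. We use exponential weights, as in \cite{CT}. Regard $\xi$ as a bi-infinite sequence, fix $j$, and let $\psi_n=e^{-\alpha|n-j|}$ with $0<\alpha\leq1$. The inequality $\|\cdot\|\leq K\|L\cdot\|$ extends to all square summable sequences. Together with \eqref{E:leibniz} it gives
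\[
\|\psi\xi\|\leq CK(\delta+\alpha)\|\psi\xi\|+CK\alpha^{-1/2}\|H\|_{C^1}.
\]
Take $\alpha=c/K$ with $c$ small. Since $K\delta\to0$, the first term can be absorbed, and
\[
|\xi_j|\leq\|\psi\xi\|\leq CK^{3/2}\|H\|_{C^1}\leq CK^{-1-2\tau}<\delta.
\]
So every solution lies in the interior of $\cT$, and $0$ is the only solution for $H=0$.

We claim that some admissible $H$ has a \emph{degenerate} solution, meaning that $1$ is an eigenvalue of $D(\phi_H\circ f)^\ell(y_0)$. This proves the proposition, because $\theta\rho^{-\eps}$ and $\delta$ tend to $0$. Assume from now on that there is no degenerate solution.

\emph{Step 3: a perturbation which is strictly convex on its own orbit.}
For any $\xi\in\cT$, whether it is a solution or not, put
\[
m_n(\xi)=m\bigl(f(\chi_{n-1}^{-1}(\xi_{n-1})),\,\chi_n^{-1}(\xi_n)\bigr).
\]
This point depends continuously on $\xi$. It is within $C\delta$ of $x_n$, so it lies in $\{\zeta=1\}$. Apply Lemma~\ref{L:convex} to $Z=\{m_n(\xi):n\in\cI\}$ with $k=4K$, and multiply the result by $s$. We obtain an admissible $H$ such that
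\begin{equation}\label{E:strict}
s\nabla^2H\bigl(m_n(\xi)\bigr)>c\theta\qquad\text{for all }n\in\cI.
\end{equation}
This condition is open in $\xi$. By compactness there are an open cover $U_1,\dots,U_p$ of $\cT$ and admissible functions $H_1,\dots,H_p$ such that $H_j$ satisfies \eqref{E:strict} at every $\xi\in U_j$. Let $\lambda_j$ be a subordinate partition of unity.

Put $H_0=0$. For $t=(t_0,\dots,t_p)$ in the standard simplex $\Delta$, let $H^t=\sum t_jH_j$. The pairs $(t,\xi)$, where $\xi$ is a solution for $H^t$, form a compact set. All solutions are non-degenerate and interior, so by the implicit function theorem this set is a covering space of $\Delta$. Its fiber over the vertex $t_0=1$ is a single point. Hence each $H^t$ has a unique solution $\xi(t)$, which is continuous in $t$.

By Brouwer's theorem the map
\[
\Delta\to\Delta,\qquad t\mapsto\bigl(0,\lambda_1(\xi(t)),\dots,\lambda_p(\xi(t))\bigr)
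\]
has a fixed point $t^*$. If $t^*_j>0$, then $j\geq1$ and $\xi(t^*)\in U_j$. Condition \eqref{E:strict} is convex in $H$. Therefore it holds for $H=H^{t^*}$ at its own solution $\xi=\xi(t^*)$.

\emph{Step 4: the index changes.}
For $t\in\Delta$ let $P(t)$ be the block diagonal symplectic matrix with blocks
\[
P_n=Dg_n(\xi_{n-1}(t))\,A_n^{-1},
\]
where $g_n$ is defined by $H^t$. We have $Df_n(\xi_{n-1})A_n^{-1}=I+O(\delta)$ and $\sigma+\theta^2\leq2\delta$. So \eqref{E:derivative} gives $P_n=I+JS_n+O(\delta)$, where $S_n=O(\theta)$ is the matrix of second derivatives of $H^t$ at $m_n(\xi(t))$ in the chart $\chi_n$. The Cayley transform $W(t)$ of $P(t)$ is therefore block diagonal, with blocks
\[
W_n=\tfrac12S_n+O(\delta).
\]
The matrix $I-P(t)T$ is the linearization of the equations defining $\xi(t)$, so it is invertible. By Lemma~\ref{L:index}(1), $\cM(W(t))$ is a continuous family of invertible matrices. At the vertex $t_0=1$ we have $W=0$. By Lemma~\ref{L:index}(2), every $\cM(W(t))$ has exactly $N$ eigenvalues of each sign.

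The matrix $S_n$ differs from the Riemannian Hessian by $O(\sigma)$. Thus admissibility and \eqref{E:strict} give
\[
sW(t^*)\geq c\theta\,\Pi-C\delta\,I.
\]
Since $K\theta\to\infty$ and $K\delta\to0$, this inequality and \eqref{E:weak} allow us to apply Lemma~\ref{L:index}(3). So $\cM(W(t^*))$ has at least $N+1$ eigenvalues of sign $s$. This contradiction proves the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{T:elliptic}.}

We prove a relative version, which is needed in the next section.

\begin{prop}\label{P:relative}
Let $f$ be non-Anosov and let $V$ be a non-empty open set.
\begin{enumerate}
\item There are rational maps $g$, arbitrarily $C^{1+\eps}$-close to $f$, with an elliptic periodic point in $V$.
\item Suppose that $f$ is rational and that $E$ is a closed set disjoint from the closure of $\bigcup_nf^n(V)$. Then one can take $g=\phi\circ f$, where $\phi$ is generated by a Hamiltonian which vanishes near $E$.
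\end{enumerate}
\end{prop}

\begin{proof}
Choose a non-empty open set $V'$ and a small $\eta>0$ such that the $\eta$-neighborhood of $V'$ lies in $V$. In case (1) let $\Lambda=\Sigma$ and $\zeta=1$. In case (2) let $\Lambda$ be the closure of $\bigcup_nf^n(V)$, and let $\zeta$ equal $1$ near $\Lambda$ and $0$ near $E$. Take $K_0$ from Proposition~\ref{P:key}, with $B=\|f\|_{C^2}+1$.

By Lemma~\ref{L:unbounded} there is $z\in V'$ with $K(f,z)>K_0$. This inequality persists for all pairs close to $(f,z)$. Apply the closing lemma in a small neighborhood of $z$, after replacing $f$ by a $C^\infty$-close rational map in case (1). We get a rational $f'$, as $C^\infty$-close to $f$ as we wish, and a periodic point $x\in V'$ with $K(f',x)>K_0$. In case (2) we have $f'=\psi\circ f$ with $\psi$ supported in $V$. Then $f'$ preserves $\bigcup_nf^n(V)$, so the orbit of $x$ lies in $\Lambda$.

If $K(f',x)=\infty$, then $x$ is not hyperbolic. Otherwise we apply Proposition~\ref{P:key}. In both cases we obtain a map with a non-hyperbolic periodic point $y\in V$, and this map is $C^{1+\eps}$-close to $f$ if $\eta$ is small.

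Let $M$ be the derivative of the first return map at $y$. If $|\tr M|<2$, we are done. Suppose $|\tr M|=2$. Compose the map with a $C^\infty$-small Hamiltonian diffeomorphism which equals the rotation $e^{tJ}$ near $y$ and is supported in a disk in $V$ missing the rest of the orbit. The new trace is $\cos t\,\tr M+\sin t\,\tr(JM)$. Its absolute value is less than $2$ for small $t\neq0$ of a suitable sign.
\end{proof}

Part (1) contains the first assertion of Theorem~\ref{T:elliptic}. For the second, let $V_1,V_2,\dots$ be a basis of non-empty open subsets of $\Sigma$. The elements of $\cD^{1+\eps}$ which are Anosov or have an elliptic periodic point in $V_k$ form an open set. It is dense by the first assertion, since smooth maps are dense in $\cD^{1+\eps}$. The intersection of these sets over all $k$ is the required residual set. \qed

\section{Proof of Theorem~\ref{T:main}}\label{S:main}

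\subsection{Construction of the diffeomorphism $g$}

\begin{lem}\label{L:island}
Let $z$ be an elliptic periodic point of $f$ and let $U$ be a neighborhood of $z$. There are arbitrarily $C^{1+\eps}$-small diffeomorphisms $\phi$, generated by Hamiltonians supported in $U$, such that $\phi\circ f$ has an island contained in $U$.
\end{lem}

\begin{proof}
Let $q$ be the minimal period of $z$. Choose a Darboux chart centered at $z$ in which $Df^q(z)$ is a rotation $R$. The germ $h=R\circ f^{-q}$ preserves area and is tangent to the identity. In the sense of Section~\ref{SS:gen} it therefore has a local generating function $H$ with vanishing $2$-jet at $z$.

Cut $H$ off at scale $r$. The resulting function $H_r$ satisfies $\|H_r\|_{C^2}=O(r)$ and $\|H_r\|_{C^3}=O(1)$, hence $\|H_r\|_{C^{2+\eps}}=O(r^{1-\eps})$. For small $r$ its support lies in $U$ and misses the other points of the orbit. Then $(\phi_{H_r}\circ f)^q=h\circ f^q=R$ near $z$.
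\end{proof}

Let $f$ be non-Anosov and let $\eta>0$. We construct smooth rational maps $f_k$, each with a finite list of islands whose orbits are disjoint. Proposition~\ref{P:relative}(1) and Lemma~\ref{L:island} give $f_1$, at $C^{1+\eps}$-distance less than $\eta/2$ from $f$, with an island in $V_1$.

Suppose that $f_{k-1}$ has been constructed, and let $E$ be the union of the orbits of its listed islands. If $V_k$ meets $E$, put $f_k=f_{k-1}$. Suppose that it does not. Enlarging the islands slightly shows that $E$ has arbitrarily small invariant neighborhoods. Hence there is a non-empty open set $V\subset V_k$ such that the closure of its orbit misses $E$. The map $f_{k-1}$ is not Anosov, since it has an island.

Proposition~\ref{P:relative}(2) and Lemma~\ref{L:island} now give a rational map $f_k$ which is at distance less than $2^{-k}\eta$ from $f_{k-1}$, coincides with $f_{k-1}$ near $E$, and has an island in $V$. The old islands remain islands. The orbit of the new one misses the invariant set $E$, and we add it to the list.

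The maps $f_k$ converge to some $g\in\cD^{1+\eps}$ at distance less than $\eta$ from $f$.

\subsection{Proof of Theorem~\ref{T:main}.}

Let $D_1,D_2,\dots$ be all the listed islands. On $\widehat D_j$ the map $g$ coincides with $f_k$ for all large $k$. The sets $\widehat D_j$ are disjoint. Every $V_k$ meets one of them, so the union of their interiors is dense.

On $D_j$ choose a smooth function of the radius which is flat on $\partial D_j$ and whose only interior critical point is the center. Extend it to $\widehat D_j$ by invariance, and to the rest of $\Sigma$ by zero. This gives a smooth $g$-invariant function $F_j$. If the numbers $c_j>0$ decrease fast enough, then $F=\sum c_jF_j$ converges in $C^\infty$. The function $F$ is $g$-invariant, and $dF\neq0$ on a dense open set. Thus $g$ is integrable.

Conversely, let $f$ be Anosov. Then every $C^1$-close area-preserving diffeomorphism is Anosov and topologically transitive, so its continuous invariant functions are constant. Finally, Anosov maps have positive entropy, so the theorem applies to every entropy-zero $f$. \qed

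\begin{proof}[Proof of Corollary~\ref{C:stable}]
If $f$ is not Anosov, then smooth maps with an island, such as $f_1$, come arbitrarily close to $f$. These maps are not transitive. A further small rotation near the center of the island makes the angle rational and produces an open set of periodic points. On the other hand, maps with only countably many periodic points are $C^\infty$-dense \cite{Ro}. So the maps near $f$ are not all conjugate.
\end{proof}

\begin{rem}\label{R:boundary}
If $f$ is Hamiltonian, then it is rational. We may use part (2) of Proposition~\ref{P:relative} from the first step on, and all the maps $f_k$ are Hamiltonian.

Now let $f$ be generated by a Hamiltonian supported in the interior of a compact surface with boundary. Cap off the boundary. Let $E_0$ be the union of the caps and of a closed collar disjoint from the support, and include $E_0$ in $E$ at every step. Then each $f_k$ is the identity near $E_0$, and $g$ is supported in the interior of the original surface. Since $g$ is the identity on $E_0$, we can add to our list a family of disjoint islands whose union is dense in $E_0$. The conclusion of Theorem~\ref{T:main} follows.
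\end{rem}

\section{Final remarks}\label{S:final}

It is stated in \cite{BK} that integrable surface maps have zero entropy, on the grounds that positive entropy yields transverse homoclinic points \cite{Ka2}. The resulting inclusion is used there to compare the integrable and the entropy-zero norms. In the class $C^{1+\eps}$, where Katok's theorem is still valid, the inclusion fails. Indeed, apply Theorem~\ref{T:main} to a Hamiltonian diffeomorphism which has a horseshoe and is supported in a disk. Horseshoes persist under $C^1$-small perturbations, so the approximating maps have both a smooth first integral and positive entropy. For geodesic flows in dimension three, smooth integrability with positive entropy was discovered by Bolsinov and Taimanov \cite{BT}.

\begin{qsnonum}
Is there an integrable $C^\infty$ area-preserving diffeomorphism of a closed surface with positive topological entropy?
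\end{qsnonum}

\begin{rem}
The proof of Proposition~\ref{P:key} does not use that $\Sigma$ is two-dimensional. It applies to any closed symplectic manifold, with the same range of $\eps$. The obstacle to extending Theorem~\ref{T:elliptic} by this method is the closing lemma.
\end{rem}

The bound $2/5$ arises as follows. We need a rotation of size about $K^{-1}$ at about $K$ points. To confine the orbit we keep the gradient of $H$ below $K^{-5/2}$. This forces the scale $\rho\approx K^{-5/2}$, and the H\"older norm becomes about $K^{-1+5\eps/2}$. We see no reason for this exponent to be optimal.

\begin{qsnonum}
Do Theorems~\ref{T:main} and~\ref{T:elliptic} hold for all $\eps<1$, or in the $C^2$-topology? When $f$ has zero entropy, can the integrable approximating maps be chosen with zero entropy as well?
\end{qsnonum}

\end{document}
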